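# One can hear the shape of a generic convex drum

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the convex plane domains determined by their Dirichlet spectrum among all convex domains form a dense $G_\delta$ set in the Hausdorff metric. No smoothness or symmetry is assumed, and the competing domain need not be generic. We also prove that a convex domain isospectral to a polygon is a polygon, and we exhibit open sets of spectrally determined convex $n$-gons.

## 1. Introduction

Kac [Ka] asked whether the Dirichlet eigenvalues of a plane domain determine it up to congruence. Gordon, Webb and Wolpert [GWW] found non-convex counterexamples. For convex plane domains the question is open, even for convex polygons (see [EG] and, for a recent statement, [E]).

The best previous positive results are of two kinds.

* *Special domains are determined within a large class.* These are discs [Ka], certain nearly circular ovals (Watanabe [Wa]), ellipses of small eccentricity among smooth domains (Hezari–Zelditch [HZ]), and regular and semi-regular polygons among convex piecewise smooth domains with straight corners (Enciso–Gómez-Serrano [EG]).
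* *The spectrum is injective on a special class.* This is known for triangles (Durso [Du], Grieser–Maronna [GM]), for parallelograms and non-obtuse trapezoids (see Hezari–Lu–Rowlett [HLR]), and for a generic class of analytic domains with a reflection symmetry (Zelditch [Ze]).

Each of these families meets the space of convex domains in a nowhere dense set. We settle the generic form of Kac's problem for convex domains.

Let $\mathcal K$ be the Baire space of compact convex subsets of $\mathbb R^2$ with nonempty interior, with the Hausdorff metric $d_H$. The spectrum of $\Omega\in\mathcal K$ is the Dirichlet spectrum $(\lambda_k)$ of its interior. We call $\Omega$ *audible* if every member of $\mathcal K$ with the same spectrum is congruent to $\Omega$.

**Theorem 1.** *The audible domains form a dense $G_\delta$ subset of $\mathcal K$.*

To our knowledge even density is new. A generic convex body is strictly convex with $C^1$ boundary [Kl], so the audible domains with these properties are also residual.

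Density comes from an explicit class of polygons. For a convex $n$-gon $P$, let $a_1,\dots,a_n$ be the side lengths in counterclockwise order, and let $\alpha_i$ be the exterior angle between sides $i$ and $i+1$. Put
$$J(P)=\sum_i\frac{\alpha_i^2}{\pi-\alpha_i}.$$

**Theorem 2.** *Let $P$ be a convex polygon with shortest side $\ell$. Suppose that*

1. *$\max_i a_i<\sqrt3\,\ell$, $\ \ell\le |P|/|\partial P|$ and $J(P)\le\pi/30$;*
2. *the $a_i$ are pairwise distinct, and the $\alpha_i$ are pairwise distinct.*

*Then $P$ is audible.*

For example, for $n\ge123$ this covers an open set of full measure in a neighbourhood of the regular $n$-gon. Let $Z_\Omega(t)=\sum_k e^{-\lambda_kt}$ be the heat trace.

**Theorem 3.** *A domain $\Omega\in\mathcal K$ is a polygon if and only if, for some constants $c_0,c_1,c_2$ and $c>0$,*
$$Z_\Omega(t)=c_0t^{-1}+c_1t^{-1/2}+c_2+O(e^{-c/t})\qquad(t\downarrow0).$$
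*In particular, a convex domain isospectral to a polygon is a polygon.*

The last assertion was known for piecewise smooth domains with straight corners [EG]. Theorem 3 removes that hypothesis from the Dirichlet theorem of [EG]; thus every regular polygon is audible. The "only if" part is the theorem of van den Berg and Srisatkunarajah [BS], which for convex polygons reads
$$Z_P(t)=\frac{|P|}{4\pi t}-\frac{|\partial P|}{8\sqrt{\pi t}}+\frac16+\frac{J(P)}{24\pi}+O(e^{-c/t}).\tag{1}$$

We make no claim about non-convex competitors, Neumann conditions, or genericity in the $C^\infty$ topology.

**Method.** The reconstruction scheme comes from O'Hara's work [OH] on the interpoint distance distribution of a polygon. There, the singularities of a function of one variable locate critical lengths, and the perimeter identifies the sides. The singularity at a side length gives data on its two end angles, and distinctness of the angles gives the cyclic order.

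We find such a function in the exponentially small remainder of (1). Two positivity properties allow us to treat arbitrary convex competitors, whereas [OH] compares two generic polygons. First, a convexity property of erosions, in the spirit of Matheron [Ma], shows that curved arcs and short sides cannot be hidden (Section 3). Second, each side contributes an explicit positive term, so different sides cannot cancel (Sections 4–6).

## 2. The heat trace as a mean area

For $R>0$, let $\mathcal E(R)$ denote the class of functions of $t$ that are $O(e^{-r^2/t})$ as $t\downarrow0$ for every $r\in(0,R)$. It is stable under multiplication by powers of $t$.

For a compact convex set $C$, write $h_C$ for its support function and put
$$\Omega\ominus C=\{z:z+C\subset\Omega\}.$$
Let $B$ be the unit disc. We use the standard inequality $|M|-|M\ominus\eta B|\le\eta|\partial M|$ for convex $M$. If $d_H(C,C')\le\eta$, then $\Omega\ominus C'\supset(\Omega\ominus C)\ominus\eta B$. Also $\Omega\ominus C$ lies in a translate of $\Omega$. Hence
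$$\big||\Omega\ominus C|-|\Omega\ominus C'|\big|\le|\partial\Omega|\,d_H(C,C').\tag{2}$$
In particular, $\Omega\ominus C$ has nonempty interior if $\operatorname{diam}C<r_\Omega:=|\Omega|/|\partial\Omega|$.

Let $b$ be the planar Brownian bridge from $0$ to $0$ in time $1$, for the generator $\Delta$. Let $X_t$ be the convex hull of the loop $\sqrt t\,b$, so that $X_t=\sqrt t\,X_1$. The Dirichlet heat kernel at $(z,z)$ is $(4\pi t)^{-1}$ times the probability that $z+\sqrt t\,b$ stays in the domain. By convexity and Fubini's theorem,
$$Y_\Omega(t):=4\pi t\,Z_\Omega(t)=\mathbb E\,|\Omega\ominus X_t|.\tag{3}$$
This representation is classical; compare [Ka, Go]. It gives $Y_\Omega(0^+)=|\Omega|$.

By Schilder's theorem and the contraction principle [DZ], $\sqrt t\,b$ satisfies a large deviation principle in the uniform norm, with speed $1/t$ and rate $\frac14\int_0^1|\gamma'|^2$. The rate is at least $\frac14\operatorname{length}(\gamma)^2$, with equality at constant speed. We need two consequences.

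**(L1)** If $F$ is a closed set of loops, all of length at least $2R$, then
$$\mathbb E\big[(1+\operatorname{diam}X_t)^2;\ \sqrt t\,b\in F\big]\in\mathcal E(R).$$
The weight is handled by Hölder's inequality, since $\operatorname{diam}X_1$ has all moments. This applies in particular to the event $\operatorname{diam}X_t\ge R$.

**(L2)** If $\sigma$ is a segment of length $s$ with an endpoint at $0$, and if $\eta>0$ and $s'>s$, then for all small $t$,
$$\mathbb P\big(d_H(X_t,\sigma)<\eta\big)\ge e^{-s'^2/t}.$$
This is the lower bound applied to a neighbourhood of the loop that runs along $\sigma$ and back.

## 3. Hearing that a domain is a polygon

Fix $\Omega\in\mathcal K$ and consider the third difference
$$\delta(C)=|\Omega\ominus C|-3\,|\Omega\ominus\tfrac23C|+3\,|\Omega\ominus\tfrac13C|-|\Omega|.$$
It is continuous in $C$ by (2), and $|\delta|\le4|\Omega|$.

**Lemma 4.** *(a) If $\operatorname{diam}C<r_\Omega$, then $\delta(C)\ge0$.*

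*(b) Let $0<s<r_\Omega$. Unless $\Omega$ is a polygon with all sides of length at least $s$, there is a segment $\sigma$ of length $s$ with $\delta(\sigma)>0$.*

*Proof.* (a) Put $M_\tau=\Omega\ominus\tau C$ and $v(\tau)=|M_\tau|$ for $0\le\tau\le1$. The body $M_\tau$ has nonempty interior and is the intersection of the half-planes $z\cdot u\le h_\Omega(u)-\tau h_C(u)$. Aleksandrov's variational formula for such intersections [Sc, §7.5] gives
$$v'(\tau)=-\int h_C\,dS_{M_\tau}=-2V(M_\tau,C),$$
where $S$ is the surface area measure and $V$ the mixed area. Convexity of $\Omega$ gives
$$(1-\mu)M_{\tau_0}+\mu M_{\tau_1}\subset M_{(1-\mu)\tau_0+\mu\tau_1}\qquad(0\le\mu\le1).$$
Mixed area is monotone and Minkowski linear, so $v'$ is convex. Since $v$ is Lipschitz,
$$\delta(C)=\int_0^{1/3}\big[v'(\tau+\tfrac23)-2v'(\tau+\tfrac13)+v'(\tau)\big]\,d\tau\ge0.$$
Equality forces $v'$ to be affine on $(0,1)$.

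(b) Call a boundary point *regular* if it has only one supporting line. Regular points are dense in $\partial\Omega$, and only finitely many faces have length at least $s$. If every regular point lies on such a face, these faces cover $\partial\Omega$, which is the excluded case.

Otherwise there is a regular point whose supporting line meets $\Omega$ in a set of length less than $s$. Choose coordinates in which this line is $y=0$ and $\Omega\subset\{y\le0\}$. Let $w(y)$ be the length of the horizontal chord at height $y$. It is continuous on the projection of $\Omega$ to the $y$-axis, and $w(0)<s$.

Take $C=\sigma=[0,s]\times\{0\}$. Then $v'(\tau)=-s\,(y_+(\tau)-y_-(\tau))$, where $y_\pm(\tau)$ are the largest and smallest heights in $M_\tau$. Both $y_+$ and $-y_-$ are concave, and
$$y_+(\tau)=\max\{y:w(y)\ge\tau s\},\qquad y_+(0^+)=0.$$
Suppose $\delta(\sigma)=0$. Then $y_+$ is affine, so $y_+(\tau)=-c\tau$ on $(0,1)$ for some $c\ge0$.

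If $c=0$, then $w(0)\ge s$, which is false. If $c>0$, then $w(y)=-sy/c$ for $-c<y\le0$. The right endpoint of the chord is concave in $y$ and the left endpoint is convex. Their difference is linear, so both are affine on this interval. Thus $\Omega$ meets $y=0$ only at a corner, contradicting regularity. ∎

**Proposition 5.** *Let $0<\ell\le r_\Omega$. Suppose $Y_\Omega(t)-Q(\sqrt t)\in\mathcal E(\ell)$ for a polynomial $Q$ of degree at most two. Then $\Omega$ is a polygon with all sides of length at least $\ell$.*

*Proof.* We have $Q(0)=|\Omega|$, and third differences annihilate $Q$. Hence by (3),
$$\mathbb E\,\delta(X_t)=Y_\Omega(t)-3Y_\Omega(4t/9)+3Y_\Omega(t/9)-|\Omega|\in\mathcal E(\ell).\tag{4}$$
If the conclusion fails, Lemma 4(b) gives a segment $\sigma$ of some length $s<\ell$ with $\delta(\sigma)>0$. We may place one endpoint at $0$. By continuity, $\delta\ge c>0$ near $\sigma$. Fix $s'\in(s,\ell)$. By Lemma 4(a) and (L2), for small $t$,
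$$\mathbb E\,\delta(X_t)\ge c\,e^{-s'^2/t}-4|\Omega|\,\mathbb P(\operatorname{diam}X_t\ge r_\Omega).$$
The last term is in $\mathcal E(\ell)$ by (L1). This contradicts (4). ∎

Taking $\ell$ small proves the "if" part of **Theorem 3**.

## 4. Splitting the remainder into side terms

Let $P$ be a convex polygon. Let $u_i$ and $e_i$ be the outer unit normal and the unit tangent of side $i$, and let $H_i=\{z:z\cdot u_i\le h_P(u_i)\}$. Define
$$T_i(C)=\{z:\ z+C\subset H_i,\quad z+C\not\subset H_{i-1},\quad z+C\not\subset H_{i+1}\}.$$

**Lemma 6.** *Suppose all $\alpha_i\le\pi/6$ and all $a_i\ge\ell$. Then for some polynomial $Q$ of degree at most two,*
$$Y_P(t)-Q(\sqrt t)-\sum_i\mathbb E\,|T_i(X_t)|\in\mathcal E(\sqrt3\,\ell).$$

*Proof.* Let $s_i\ge0$ be the side lengths of the polygon circumscribed about $C$ with normals $u_i$. They are linear in the numbers $h_C(u_j)$. Consider the lines
$$\Lambda_i=\{z:z\cdot u_i=h_P(u_i)-h_C(u_i)\}.$$
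The closed polygonal path with vertices $\Lambda_i\cap\Lambda_{i+1}$ has edge vectors $l_ie_i$, where $l_i=a_i-s_i$. Its signed area $A(C)$ is a quadratic polynomial in the $h_C(u_j)$.

If $l_i\ge0$, then $T_i(C)$ is empty. If $l_i<0$, it is the triangle bounded by $\Lambda_{i-1},\Lambda_i,\Lambda_{i+1}$, with base $|l_i|$ and base angles $\alpha_{i-1},\alpha_i$. We claim that
$$|P\ominus C|=A(C)+\sum_i|T_i(C)|\qquad\text{if }\operatorname{diam}C<\sqrt3\,\ell.\tag{5}$$

Choose points of $C$ on sides $i-2$ and $i+2$ of the circumscribed polygon. Projecting the boundary path between them onto $e_i$ gives
$$\operatorname{diam}C\ge\cos(\pi/6)\,(s_{i-1}+s_i+s_{i+1}).$$
So $s_{i-1}+s_i+s_{i+1}<2\ell$ for all $i$, and therefore
$$l_i+l_{i+1}>0,\qquad l_{i-1}+l_i+l_{i+1}>0.\tag{6}$$
In particular, no two negative $l_i$ are adjacent.

Delete every line $\Lambda_i$ with $l_i<0$, and use $\Lambda_{i-1}\cap\Lambda_{i+1}$ as a vertex instead. Each deletion removes a clockwise circuit around $T_i(C)$, so it adds $|T_i(C)|$ to the signed area. It shortens each neighbouring edge by less than $|l_i|$, because $T_i(C)$ is obtuse at its apex. By (6), all remaining edges have nonnegative signed length.

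The directions of these edges turn through angles in $(0,\pi/3]$ with sum $2\pi$. The new path therefore bounds a convex polygon, which is the intersection of the remaining half-planes $H_j\ominus C$. For a deleted index $i$, the maximum of $z\cdot u_i$ on this polygon is attained at the apex of $T_i(C)$, and the apex lies in $H_i\ominus C$. So the polygon is $P\ominus C$. This proves (5).

Now take $C=X_t$. The expectation of $A(X_t)$ is a polynomial of degree at most two in $\sqrt t$. Every term of (5) is $O((1+\operatorname{diam}X_t)^2)$, so (L1) bounds the contribution of the event $\operatorname{diam}X_t\ge\sqrt3\,\ell$. ∎

## 5. The contribution of one side

For $0<\alpha<\pi/2$, put $\nu=\nu_\alpha=\pi/(\pi-\alpha)\in(1,2)$ and
$$m_\alpha(\tau)=\frac{\sinh\alpha\tau}{\sinh(\pi-\alpha)\tau}.$$
Its cosine transform is [GR, §3.981]
$$d_\alpha(s):=\frac1\pi\int_0^\infty m_\alpha(\tau)\cos s\tau\,d\tau=\frac{\nu}{2\pi}\,\frac{\sin\nu\alpha}{\cosh\nu s+\cos\nu\alpha}.\tag{7}$$
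Since $\nu\alpha=\pi(\nu-1)\in(0,\pi)$, the function $d_\alpha$ is positive, even, and strictly decreasing in $|s|$. For $\xi,\eta>0$ put
$$\rho_\alpha(\xi,\eta)=d_\alpha(\xi-\eta)-d_\alpha(\xi+\eta)=\frac2\pi\int_0^\infty m_\alpha(\tau)\sin\tau\xi\,\sin\tau\eta\,d\tau.\tag{8}$$
This is positive. Let $\mu_{\alpha\beta}$ be the image of the measure $\rho_\alpha\rho_\beta\,d\xi\,d\eta$ under
$$(\xi,\eta)\mapsto w=\tfrac12(\cosh\xi+\cosh\eta).$$

**Proposition 7.** *Let $T=T_i$ correspond to a side of length $a$ whose end vertices have exterior angles $\alpha,\beta<\pi/2$. Then*
$$\frac{\mathbb E\,|T(X_t)|}{4\pi t}-\frac1{\sqrt{\pi t}}\int aw\,e^{-a^2w^2/t}\,d\mu_{\alpha\beta}(w)\in\mathcal E(2a).$$

*Proof.* Write $z=x+iy$. Place the side on $[0,a]$, with the polygon above it, and let $H=\{y>0\}$. Define
$$W_1=\{0<\arg z<\pi-\alpha\},\qquad W_2=\{\beta<\arg(z-a)<\pi\}.$$
Put $A_j=H\setminus W_j$, and let $\Gamma_j$ be the ray $H\cap\partial W_j$. Then $A_1\subset\{x<0\}$ and $A_2\subset\{x>a\}$.

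Give the loops $z+\sqrt t\,b$ the measure $(4\pi t)^{-1}dz\,d\mathbb P$, and keep only those that stay in $H$. Then $\Phi(t):=(4\pi t)^{-1}\mathbb E|T(X_t)|$ is the mass of the loops that visit both $A_1$ and $A_2$.

*Step 1: counting crossings.* We decompose loops at their crossings, as is usual for the Brownian loop measure [LW, Db]. Let $[12]$ be the set of loops that visit $A_1$ and later $A_2$. Define $[21]$, $[121]$ and $[212]$ similarly. The set of loops visiting both $A_1$ and $A_2$ is the disjoint union of
$$[12]\setminus[121],\qquad[21]\setminus[212],\qquad[121]\cap[212].$$
Let $\Phi_1,\Phi_2,\Phi_3$ be their masses.

A loop in the third set has four cyclically ordered points at which the successive increments of $x$ alternate in sign and have size at least $a$. This is a closed, translation invariant condition, and it forces length at least $4a$. Since $|T(X_t)|=O((1+\operatorname{diam}X_t)^2)$, (L1) gives $\Phi_3\in\mathcal E(2a)$.

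Let $n_j(s;z,z')$ be the Dirichlet heat kernel of $W_j$. Let $k_j(s;z,p)$, for $p\in\Gamma_j$, be the joint density of the time and place at which Brownian motion started at $z$ leaves $W_j$. Parametrize loops by $[0,t]$. A loop in the first set starts at some $z\in W_1$ and leaves $W_1$ at some $p\in\Gamma_1$. It then leaves $W_2$ at some $q\in\Gamma_2$, and returns to $z$ inside $W_1$. By the strong Markov property,
$$\Phi_1(t)=\int_{s_1+s_2+s_3=t}\iiint k_1(s_1;z,p)\,k_2(s_2;p,q)\,n_1(s_3;q,z)\,dz\,dp\,dq\ ds_1\,ds_2.$$
The Markov property also gives $\int n_1(s_3;q,z)k_1(s_1;z,p)\,dz=k_1(s_1+s_3;q,p)$. Hence
$$\Phi_1(t)=\int_0^t s\iint k_1(s;q,p)\,k_2(t-s;p,q)\,dp\,dq\,ds.$$
The same formula holds for $\Phi_2$ with the weight $s$ replaced by $t-s$. Let $\hat k_j$ be the Laplace transform of $k_j$ in time, evaluated at $\kappa^2$ with $\kappa>0$. Adding the two formulas gives
$$\Theta(\kappa):=\int_0^\infty e^{-\kappa^2t}\,\frac{\Phi_1+\Phi_2}{t}\,dt=\int_{\Gamma_2}\int_{\Gamma_1}\hat k_1(q,p)\,\hat k_2(p,q)\,dp\,dq.\tag{9}$$
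All integrands are nonnegative, which justifies the interchanges.

*Step 2: passing to the midline.* Let
$$G(z,z')=\frac1{2\pi}\big[K_0(\kappa|z-z'|)-K_0(\kappa|z-\overline{z'}|)\big]$$
be the Dirichlet Green function of $\kappa^2-\Delta$ in $H$. Put $z_y=a/2+iy$. By reflection, the Poisson kernels of the quadrants $H\cap\{x<a/2\}$ and $H\cap\{x>a/2\}$ at $z_y$ are
$$\omega_1(p,y)=-2\,\partial_{x'}G(p,z')|_{z'=z_y},\qquad\omega_2(q,y)=2\,\partial_{x'}G(q,z')|_{z'=z_y}.$$
A path between the two rays must cross the midline, so
$$\hat k_1(q,p)=\int_0^\infty\omega_2(q,y)\,\hat k_1(z_y,p)\,dy,\qquad\hat k_2(p,q)=\int_0^\infty\omega_1(p,y')\,\hat k_2(z_{y'},q)\,dy'.$$
Substitute these into (9), and use reflection in the midline for the integral over $\Gamma_2$. We get
$$\Theta(\kappa)=\int_0^\infty\!\!\int_0^\infty N_\alpha(y,y')\,N_\beta(y',y)\,dy\,dy',\tag{10}$$
where
$$N_\alpha(y,y')=-2\,\partial_{x'}D_\alpha(z_y,z')|_{z'=z_{y'}},\qquad D_\alpha(z,z')=\int_{\Gamma_1}\hat k_1(z,p)\,G(p,z')\,dp.$$
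The function $D_\alpha(\cdot,z')$ is the bounded solution of $(\kappa^2-\Delta)D=0$ in $W_1$ that equals $G(\cdot,z')$ on $\Gamma_1$ and vanishes on the positive real axis.

*Step 3: the wedge.* As in [BS], we use the Kontorovich–Lebedev representation. Let $z=re^{i\varphi}\in W_1$ and $z'=r'e^{i\varphi'}$ with $0<\varphi'<\pi/2$. We claim that
$$D_\alpha(z,z')=\frac2{\pi^2}\int_0^\infty m_\alpha(\tau)\,K_{i\tau}(\kappa r)\sinh\tau\varphi\ K_{i\tau}(\kappa r')\sinh\tau\varphi'\,d\tau.\tag{11}$$

Shifting the contour in $K_{i\tau}(r)=\frac12\int_{\mathbb R}e^{-r\cosh\xi+i\tau\xi}\,d\xi$ gives, for $|\psi|<\pi/2$,
$$e^{\tau\psi}K_{i\tau}(r)=\int_0^\infty e^{-r\cos\psi\cosh\xi}\cos(\tau\xi-r\sin\psi\sinh\xi)\,d\xi.\tag{12}$$
Hence $|K_{i\tau}(r)|\le e^{-\tau\psi}K_0(r\cos\psi)$. Also $m_\alpha(\tau)\sinh\tau\varphi\le\sinh\alpha\tau$. Choose $\psi<\pi/2$ with $2\psi>\alpha+\varphi'$. These bounds show that the integral in (11) converges locally uniformly on $\overline{W_1}\setminus\{0\}$ and is $O(1+|\log r|)$.

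The integral solves the equation and vanishes at $\varphi=0$. At $\varphi=\pi-\alpha$ it equals $G(z,z')$, by the formula [GR, §6.794]
$$K_0\Big(\sqrt{r^2+r'^2-2rr'\cos\vartheta}\Big)=\frac2\pi\int_0^\infty K_{i\tau}(r)K_{i\tau}(r')\cosh\big((\pi-\vartheta)\tau\big)\,d\tau\qquad(0<\vartheta<2\pi)$$
with $\vartheta=\pi-\alpha\mp\varphi'$. By the maximum principle, the difference of the two sides of (11) is bounded in modulus by every positive multiple of the positive harmonic function $(r^{1/2}+r^{-1/2})\sin(\varphi/2+\pi/4)$. This proves (11).

For $x>0$, formula (12) with $\psi=\pm\varphi$ gives
$$K_{i\tau}(\kappa r)\sinh\tau\varphi=\int_0^\infty\chi_\xi(z)\sin\tau\xi\,d\xi,\qquad\chi_\xi(z)=e^{-\kappa x\cosh\xi}\sin(\kappa y\sinh\xi).$$
Insert this in (11) and use (8). The integrals converge absolutely, and for $x,x'>0$ we obtain
$$D_\alpha(z,z')=\frac1\pi\int_0^\infty\!\!\int_0^\infty\rho_\alpha(\xi,\eta)\,\chi_\xi(z)\,\chi_\eta(z')\,d\xi\,d\eta.$$

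*Step 4: Plancherel's theorem.* With $w=\frac12(\cosh\xi+\cosh\eta)$, Step 3 gives
$$N_\alpha(y,y')=\frac{2\kappa}\pi\iint\rho_\alpha\,e^{-\kappa aw}\cosh\eta\ \sin(\kappa y\sinh\xi)\sin(\kappa y'\sinh\eta)\,d\xi\,d\eta.$$
In the variables $(\kappa\sinh\xi,\kappa\sinh\eta)$, this is the unitary double sine transform of the square integrable function $\rho_\alpha e^{-\kappa aw}/(\kappa\cosh\xi)$. Likewise $N_\beta(y',y)$ is the transform of $\rho_\beta e^{-\kappa aw}/(\kappa\cosh\eta)$. So (10) becomes
$$\Theta(\kappa)=\iint\rho_\alpha\rho_\beta\,e^{-2\kappa aw}\,d\xi\,d\eta=\int e^{-2\kappa aw}\,d\mu_{\alpha\beta}(w).$$
Now use
$$e^{-2\kappa x}=\int_0^\infty e^{-\kappa^2t}\,\frac{x\,e^{-x^2/t}}{\sqrt{\pi t}}\,\frac{dt}t.$$
By (9) and uniqueness of Laplace transforms, $\Phi_1+\Phi_2$ equals the integral term in the proposition for almost every $t$. That term and $\Phi$ are continuous in $t$, so the bound on $\Phi_3$ completes the proof. ∎

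## 6. The side term determines its two angles

**Lemma 8.** *Let $\alpha,\beta\in(0,\pi/2)$.*

*(a) The measure $\mu_{\alpha\beta}$ has a continuous density $f_{\alpha\beta}$ that vanishes on $(0,1]$ and is positive and real analytic on $(1,\infty)$. Moreover $\int w^{-1}d\mu_{\alpha\beta}<\infty$.*

*(b) The function $f_{\alpha\beta}$ determines the unordered pair $\{\alpha,\beta\}$.*

*Proof.* (a) Put $g_\alpha(u)=d_\alpha(2u)$ and substitute $\xi=u+v$, $\eta=u-v$. By symmetry, $\mu_{\alpha\beta}$ is the image under $w=\cosh u\cosh v$ of the measure $\frac12F\,du\,dv$ on $\mathbb R^2$, where
$$F(u,v)=\big(g_\alpha(u)-g_\alpha(v)\big)\big(g_\beta(u)-g_\beta(v)\big).$$
The function $F$ is analytic, and positive where $|u|\ne|v|$. It is bounded, which gives the integrability statement.

The map $u\mapsto\operatorname{sgn}(u)\sqrt{\log\cosh u}$ is an analytic diffeomorphism of $\mathbb R$. Let $U$ be its inverse, so that $U'(0)=\sqrt2$. Polar coordinates with $r=\sqrt{\log w}$ give
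$$f_{\alpha\beta}(w)=\frac1{4w}\int_0^{2\pi}F\big(U(r\cos\vartheta),U(r\sin\vartheta)\big)\,U'(r\cos\vartheta)\,U'(r\sin\vartheta)\,d\vartheta.$$
This is positive and analytic for $w>1$. Taylor expansion at $r=0$ gives
$$f_{\alpha\beta}(w)\sim\frac\pi2\,g_\alpha''(0)\,g_\beta''(0)\,(w-1)^2\qquad(w\downarrow1),\tag{13}$$
which also proves continuity.

(b) Assume $\alpha\le\beta$. Put $I[g](\zeta)=\int_{\mathbb R}g(u)(\cosh u)^{-\zeta}\,du$. For $\operatorname{Re}\zeta>0$,
$$\int w^{-\zeta}\,d\mu_{\alpha\beta}(w)=I[1]\,I[g_\alpha g_\beta]-I[g_\alpha]\,I[g_\beta].\tag{14}$$
By (7), $g_\alpha(u)$ is comparable to $e^{-2\nu_\alpha|u|}$, and $-2\nu_\alpha\in(-4,-2)$. The factors in (14) therefore behave as follows.

* $I[1]=\sqrt\pi\,\Gamma(\zeta/2)/\Gamma((\zeta+1)/2)$ is meromorphic, with poles only at $0,-2,-4,\dots$
* $I[g_\alpha g_\beta]$ is holomorphic for $\operatorname{Re}\zeta>-4$.
* $I[g_\alpha]$ and $I[g_\beta]$ are holomorphic for $\operatorname{Re}\zeta>-2\nu_\alpha$. As real $\zeta\downarrow-2\nu_\alpha$, the first tends to $+\infty$ and the second stays above a positive constant.

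So (14) continues meromorphically to $\operatorname{Re}\zeta>-2\nu_\alpha$, and $-2\nu_\alpha$ is its first real singularity to the left of $-2$. This determines $\alpha$.

Then (13) determines
$$|g_\beta''(0)|=\frac{2\nu^3}{\pi}\,\frac{\sin\pi(\nu-1)}{(1+\cos\pi(\nu-1))^2},\qquad\nu=\nu_\beta.$$
The right side is strictly increasing for $\nu\in(1,2)$, so $\beta$ is determined. ∎

## 7. Proof of Theorem 2

Let $P$ satisfy the hypotheses, and let $\Omega\in\mathcal K$ have the same spectrum. By Theorem 3, $\Omega$ is a polygon. By (1), it has the same area, perimeter and value of $J$ as $P$. The function $\alpha^2/(\pi-\alpha)$ is increasing and equals $\pi/30$ at $\pi/6$. So all exterior angles of both polygons are at most $\pi/6$.

Define
$$f_P(x)=\sum_i\frac1{a_i}\,f_{\alpha_{i-1}\alpha_i}(x/a_i),$$
and define $f_\Omega$ in the same way. Lemma 6 and Proposition 7 give a polynomial $Q_P$ of degree at most two with
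$$Y_P(t)-Q_P(\sqrt t)-4\sqrt{\pi t}\int_\ell^\infty x\,e^{-x^2/t}f_P(x)\,dx\in\mathcal E(\sqrt3\,\ell).\tag{15}$$

*Step 1: $\Omega$ has no short sides.* By (15), $Y_\Omega(t)-Q_P(\sqrt t)\in\mathcal E(\ell)$. Since $\ell\le r_P=r_\Omega$, Proposition 5 shows that all sides of $\Omega$ have length at least $\ell$. Hence (15) holds for $\Omega$ with the same $\ell$, and necessarily $Q_\Omega=Q_P$.

*Step 2: $f_P=f_\Omega$ on $(0,\sqrt3\,\ell)$.* Fix $r\in(\ell,\sqrt3\,\ell)$ and put
$$\Psi(s)=\int_\ell^r x\,e^{s(r^2-x^2)}\big(f_P(x)-f_\Omega(x)\big)\,dx.$$
This is an entire function of exponential type, bounded for $\operatorname{Re}s\le0$. Subtract the two versions of (15) at $t=1/s$. The integrals over $x>r$ are $O(e^{-sr^2})$, so $\Psi$ is also bounded on the positive real axis.

The Phragmén–Lindelöf principle in the two right quadrants shows that $\Psi$ is bounded, hence constant. It tends to $0$ as $s\to-\infty$, so $\Psi=0$. Uniqueness of Laplace transforms gives $f_P=f_\Omega$ on $(\ell,r)$.

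*Step 3: the sides and their end angles.* Let $f_{P,c}$ be the sum of those terms of $f_P$ that come from sides of length exactly $c$, and define $f_{\Omega,c}$ likewise. We claim that $f_{P,c}=f_{\Omega,c}$ for all $c<\sqrt3\,\ell$.

Only finitely many values of $c$ can fail; suppose $c$ is the smallest. On a short interval to the right of $c$,
$$f_{P,c}-f_{\Omega,c}=f_P-f_\Omega=0.$$
The left side is analytic on $(c,\infty)$ and zero on $(0,c]$. So it vanishes identically, a contradiction.

Each $a_i$ is less than $\sqrt3\,\ell$, and $f_{P,a_i}\ne0$. Thus $\Omega$ has a side of length $a_i$ for every $i$. The $a_i$ are distinct and sum to $|\partial P|=|\partial\Omega|$. So $\Omega$ has exactly one side $E_i$ of each length $a_i$, and no other sides. By Lemma 8(b), the exterior angles at the ends of $E_i$ are $\alpha_{i-1}$ and $\alpha_i$.

*Step 4: the cyclic order.* The end of $E_i$ with exterior angle $\alpha_i$ belongs to one other side. Since the $\alpha_j$ are distinct, the only other side with that angle at an end is $E_{i+1}$. So $\Omega$ and $P$ have the same cyclic sequence of sides and angles, up to orientation. They are congruent. ∎

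## 8. Proof of Theorem 1

*Density.* Every member of $\mathcal K$ can be approximated by convex bodies with smooth boundary. In such a body, of perimeter $L$, inscribe the $n$-gon whose vertices are equally spaced in arclength. We may assume the curvature is positive, so that all $n$ points are vertices.

As $n\to\infty$, the sides are uniformly $(1+o(1))L/n$ and the exterior angles are $O(1/n)$. Hence $J=O(1/n)$, while the ratio of area to perimeter has a positive limit. For large $n$, condition 1 of Theorem 2 holds with strict inequalities, and so it survives small perturbations of the vertices.

For $i\ne j$, the functions $a_i-a_j$ and $\alpha_i-\alpha_j$ are real analytic in the vertices. Neither is locally constant, because in each case some vertex affects the first term and not the second. An arbitrarily small perturbation therefore achieves condition 2. By Theorem 2, audible domains are dense.

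*The $G_\delta$ property.* This is a standard compactness argument; compare [GSW] in geometric tomography. Let $\operatorname{dist}(\Omega,\Omega')$ be the infimum of $d_H(\Omega,g\Omega')$ over isometries $g$. Put
$$\mathcal F_k=\{\Omega\in\mathcal K:\ \text{some isospectral }\Omega'\in\mathcal K\text{ has }\operatorname{dist}(\Omega,\Omega')\ge1/k\}.$$
The audible set is the complement of $\bigcup_k\mathcal F_k$. It suffices to show that each $\mathcal F_k$ is closed.

Every eigenvalue is continuous on $\mathcal K$. Indeed, if $\Omega_j\to\Omega$ and $0$ is interior to $\Omega$, then $(1-\varepsilon)\Omega\subset\Omega_j\subset(1+\varepsilon)\Omega$ for large $j$, and domain monotonicity applies.

Let $\Omega_j\in\mathcal F_k$ converge to $\Omega\in\mathcal K$, and let $\Omega_j'$ be corresponding isospectral partners. Then $|\Omega_j'|=|\Omega_j|\to|\Omega|>0$, and $\lambda_1(\Omega_j')$ is bounded. A convex body of minimal width $w$ has $\lambda_1\ge\pi^2/w^2$, and its area is at least $\frac12w$ times its diameter. So the diameters of the $\Omega_j'$ are bounded.

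After translations, Blaschke's selection theorem gives a subsequence converging to a compact convex set $\Omega'$. Its area is $|\Omega|$, so $\Omega'\in\mathcal K$. By continuity, $\Omega'$ is isospectral to $\Omega$ and $\operatorname{dist}(\Omega,\Omega')\ge1/k$. Thus $\Omega\in\mathcal F_k$. ∎
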